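\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[Large values and absence of quadratic resonance]{Large values and absence of quadratic resonance for exponential sums of Fourier coefficients of a Maass form for $SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A(m,n)$ be the Fourier coefficients of a Hecke--Maass cusp form for $SL_3(\Z)$. We prove that $A(1,n)$ is orthogonal, with a power saving, to every two-step nilsequence, uniformly in the frequencies. The proof rests on two new estimates for the sum $\sum_{n\le X}A(1,n)e(n\alpha)$. Its twelfth moment is $O(X^{8+\ve})$, and no set of frequencies of measure $X^{-1/4-\eta}$ carries more than a polynomially small share of its mean square. It follows that the shifted convolution sums of $A(1,n)$ with its conjugate are $O(X^{7/10+\ve})$ in mean square. All results are unconditional.
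\end{abstract}

\maketitle

\section{Introduction}

The main tool for studying the oscillation of Fourier coefficients on $GL_3$ is the Voronoi formula of Miller--Schmid \cite{MS} and Goldfeld--Li \cite{GL}. Let $f$ be a Hecke--Maass cusp form for $SL_3(\Z)$ with coefficients $A(m,n)$, where $A(1,1)=1$. For $\psi\in C_c^\infty(\R^+)$ and $(a,c)=1$ the formula reads
\begin{equation}\label{vor}
\sum_{n\ge1}A(1,n)e\Big(\frac{an}c\Big)\psi(n)
=c\sum_\pm\sum_{d\mid c}\sum_{n\ge1}\frac{A(n,d)}{nd}\Kl\Big(\bar a,\pm n;\frac cd\Big)\Psi_\pm\Big(\frac{nd^2}{c^3}\Big).
\end{equation}
Here $\Kl$ is the classical Kloosterman sum, and
\begin{equation}\label{Psi}
\Psi_\pm(x)=\frac1{2\pi i}\int_{(\sigma)}x^{-s}\gamma_\pm(s)\tilde\psi(-s)\,ds\qquad(\sigma\ge-1/2),
\end{equation}
with $\tilde\psi$ the Mellin transform. The functions $\gamma_\pm$ are the usual combinations of quotients of gamma factors. They are holomorphic for $\sigma\ge-1/2$ and satisfy $\gamma_\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma+3/2}$.

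From \eqref{vor}, Miller \cite{Mi} deduced the uniform bound
\begin{equation}\label{miller}
S(\alpha,X):=\sum_{n\le X}A(1,n)e(n\alpha)\ll X^{3/4+\ve}.
\end{equation}
Ren and Ye \cite{RY} treated the twists $e(\alpha n^\beta)$ on $GL_m$. For $m=3$ they found resonance at $\beta=1/3$, and their upper bound becomes trivial at $\beta=2/3$. They left the case of large $\beta$ as an open problem. Kumar, Mallesham and Singh \cite{KMS} later reached $\beta<7/9$; see also the second moment estimates of Dasgupta, Leung and Young \cite{DLY}. These results concern phases whose derivative is small.

On $GL_2$, a power saving for quadratic polynomial phases was obtained by Pitt \cite{Pi} and improved by Liu and Ren \cite{LR}. Quadratic polynomials are only a small part of the quadratic oscillations that a sequence can have. By the inverse theorem for the Gowers norm $U^3$, the complete class is that of the two-step nilsequences (see Green--Tao \cite{GT}, where the M\"obius function is treated). For general nilsequences, the published estimates for automorphic coefficients use multiplicativity and save at most a logarithm; see Matthiesen \cite{Ma}, He--Wang \cite{HW}, and \cite{CPZ} for polynomial phases.

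Our aim is a power saving on $GL_3$ for this whole class. We begin with two results on the linear sums.

\begin{theorem}\label{T1}
For $X\ge2$ and $\ve>0$,
\[
\int_0^1|S(\alpha,X)|^{12}\,d\alpha\ll_{f,\ve}X^{8+\ve}.
\]
\end{theorem}

Parseval's identity and \eqref{miller} give the exponent $17/2$. By Bernstein's inequality, any exponent below $8$ would improve \eqref{miller}. H\"older's inequality between the second and twelfth moments gives the following, in which \eqref{miller} alone gives the exponent $5/2$.

\begin{corollary}
We have
\[
\sum_{0\le h\le X}\Big|\sum_{n\le X-h}A(1,n+h)\overline{A(1,n)}\Big|^2\ll_{f,\ve}X^{12/5+\ve}.
\]
\end{corollary}

\begin{theorem}\label{T2}
For each $\eta>0$ there is $\delta>0$ such that every measurable set $\Omega\subset\R/\Z$ of measure at most $X^{-1/4-\eta}$ satisfies
\[
\int_\Omega|S(\alpha,X)|^2\,d\alpha\ll_{f,\eta}X^{1-\delta}.
\]
\end{theorem}

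No structure is required of $\Omega$. In place of $1/4$, the bound \eqref{miller} gives $1/2$ and Theorem \ref{T1} gives $2/5$. Our main theorem needs a number below $1/3$.

\begin{theorem}\label{T3}
Let $\mathcal N$ be a connected, simply connected nilpotent Lie group of step at most two, let $\Lambda$ be a lattice in $\mathcal N$, and fix a Riemannian metric on $\mathcal N/\Lambda$. There is $\delta>0$, depending only on $\dim\mathcal N$, such that
\[
\sum_{n\le X}A(1,n)\Phi(g^nx)\ll_{f,\mathcal N/\Lambda}\|\Phi\|_{\rm Lip}\,X^{1-\delta},
\]
uniformly for $g\in\mathcal N$, $x\in\mathcal N/\Lambda$ and Lipschitz functions $\Phi$ on $\mathcal N/\Lambda$.
\end{theorem}

The norm $\|\Phi\|_{\rm Lip}$ includes the supremum. The theorem covers the phases $e(\alpha n^2+\beta n)$, and also bracket phases such as $\omega(\beta n)e(\alpha n\lfloor\beta n\rfloor)$, where $\omega$ is a Lipschitz function on $\R/\Z$ vanishing at $0$. We assume neither a Diophantine condition nor the Ramanujan conjecture. The general problem of Ren and Ye, with arbitrary $m$ and $\beta$, is not solved here; see Section 7.

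The proofs draw on several known ideas. Theorem \ref{T1} uses the Hal\'asz--Montgomery method with subdivision, as in Heath-Brown's twelfth moment \cite{HB12}. Theorem \ref{T2} uses Young's large sieve for rationals \cite{Yo}. Theorem \ref{T3} uses Jutila's circle method \cite{Ju} with factorable moduli, a choice due to Munshi \cite{Mu}. Its last step is an operator version of the $q$-analogue of van der Corput's method \cite{HBq,GR}. A related use of iterated commutators to remove tensor factors occurs in \cite{BK}.

Section 2 contains preliminaries. Theorems \ref{T1} and \ref{T2} are proved in Sections 3 and 4, and Theorem \ref{T3} in Sections 5 and 6.

\section{Consequences of Voronoi's formula}

The number $\ve>0$ is arbitrarily small and may change from line to line. A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$. We write $n\sim Y$ for $Y<n\le2Y$, and $\hat b(y)=\sum_nb(n)e(ny)$ for a finite sequence $b$. Norms on finite sets are unnormalized $\ell^2$ norms.

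Rankin--Selberg theory, the Hecke relations and the bound $A(1,d)\ll d^{5/14+\ve}$ of Kim--Sarnak \cite{KS} give
\begin{equation}\label{RS}
\sum_{n\le x}|A(n,d)|^2\ll d^{3/4}x .
\end{equation}
Fix a smooth function $w$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, and put
\[
G(\alpha)=N^{-1/2}\sum_nA(1,n)w(n/N)e(n\alpha),\qquad\text{so that}\quad\|G\|_2\ll1 .
\]
The sum $S(\alpha,X)$ splits into $O(\log X)$ sums over intervals contained in some $[N,2N]$ with $N\le X$. Each of these is the convolution of $N^{1/2}G$ with a kernel of $L^1$ norm $O(\log X)$. It therefore suffices to prove Theorems \ref{T1} and \ref{T2} for $N^{1/2}G$, with $N$ in place of $X$ and $N$ large.

Let $c\le C$ and $\max(1,N|\xi|)\le K$, where $C,K\le N$. Put $w_\xi(y)=w(y)e(N\xi y)$ and
\[
M=(CK)^3N^{\ve-1}.
\]
Then $\tilde w_\xi(\sigma+it)\ll_{\sigma,j}(1+|t|/K)^{-j}$. Taking $\sigma$ large in \eqref{Psi} shows that the terms with $nd^2>M$ are negligible. For the other terms we take $\sigma=-1/2$. Up to a negligible error,
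\begin{equation}\label{G1}
G\Big(\frac ac+\xi\Big)=\sum_\pm\sum_{d\mid c}\sum_{n\le M/d^2}\frac{A(n,d)}{\sqrt{nc}}\Kl\Big(\bar a,\pm n;\frac cd\Big)v_\pm\Big(\frac{nd^2N}{c^3}\Big),
\end{equation}
where
\begin{equation}\label{v}
v_\pm(y)=\frac1{2\pi}\int_\R y^{-it}\gamma_\pm(-\tfrac12+it)\tilde w_\xi(\tfrac12-it)\,dt .
\end{equation}
We rewrite this as
\begin{equation}\label{G2}
\begin{gathered}
G\Big(\frac ac+\xi\Big)=\sum_{d\mid c}\int_\R\tilde w_\xi(\tfrac12-it)\,c^{3it}B_{d,t}(a,c)\,dt,\\
B_{d,t}(a,c)=c^{-1/2}\sum_{0<|n|\le M/d^2}b_{d,t}(n)\Kl(\bar a,n;c/d),
\end{gathered}
\end{equation}
where $2\pi b_{d,t}(\pm n)=\gamma_\pm(-\frac12+it)A(n,d)n^{-1/2}(nd^2N)^{-it}$. These coefficients do not depend on $a$, $c$ or $\xi$, and $\|b_{d,t}\|^2\ll d^{3/4}N^\ve$. If $|\xi|\le1/N$, the weight in the integral is $O((1+|t|)^{-2})$, so mean square estimates may be proved for one $t$ at a time. Opening the Kloosterman sum gives
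\begin{equation}\label{one}
\sums_{a\bmod c}|B_{d,t}(a,c)|^2\le\sums_{x\bmod c/d}\Big|\hat b_{d,t}\Big(\frac{xd}c\Big)\Big|^2\ll\Big(\frac M{d^2}+\frac cd\Big)d^{3/4}N^\ve .
\end{equation}

\begin{lemma}\label{mean}
For $1\le C\le N$ and $0<\Delta\le1$,
\[
\sum_{c\le C}\ \sums_{a\bmod c}\int_{-\Delta}^{\Delta}\Big|G\Big(\frac ac+\xi\Big)\Big|^2d\xi\ll N^\ve\Big(C^2\Delta+\frac{C^3(1+N\Delta)^3}{N^2}\Big).
\]
\end{lemma}

\begin{proof}
For $\Delta\le1/N$, use \eqref{G2}, the first inequality in \eqref{one}, and the large sieve. Otherwise let $K=N\Delta$ and truncate \eqref{G2} at $|t|\le KN^\ve$. Plancherel's theorem for the Fourier and Mellin transforms gives
\[
\int_\R\Big|\int_\R\tilde w_\xi(\tfrac12-it)D(t)\,dt\Big|^2d\xi\ll\frac1N\int_\R|D(t)|^2dt .
\]
Now apply \eqref{one} and Gallagher's hybrid large sieve \cite{Ga}, separately for the two signs of $n$. The divisor $d$ contributes $\ll N^{\ve-1}(C^2K+M)d^{-5/4}$, and we sum over $d$.
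\end{proof}

\begin{lemma}\label{wkb}
Let $K=\max(1,N|\xi|)\le N$. For $N^{-2}\le y\le K^3N^\ve$, up to a negligible error,
\[
v_\pm(y)=e\big(-2\operatorname{sgn}(\xi)\sqrt{y/K}\big)u_\pm(y),\qquad y^ju_\pm^{(j)}(y)\ll_jN^{(j+1)\ve}.
\]
If $K>N^\ve$, then $u_\pm$ is supported on $y\asymp K^3$.
\end{lemma}

\begin{proof}
For $K\le N^\ve$, differentiate \eqref{v}; the exponential obeys the same derivative bounds. For $K>N^\ve$ we use stationary phase in the uniform form of \cite{KPY}. It shows that $\tilde w_\xi(\frac12-it)$ is negligible unless $t\asymp N\xi$, and that it is then $K^{-1/2}(|t|/2\pi eK)^{-it}$ times a non-oscillating function. By Stirling's formula, $\gamma_\pm(-\frac12+it)$ is $(|t|/2\pi e)^{3it}$ times a non-oscillating function. The phase in \eqref{v} is thus $t\log(Kt^2/(2\pi e)^2y)$. It is stationary at $|t|=2\pi\sqrt{y/K}$, where it equals $-2t$ and has second derivative $2/t$. A second application of stationary phase proves the lemma.
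\end{proof}

\begin{lemma}\label{weil}
If $(\alpha\beta,q)=1$, then
\[
\sum_{\substack{x\bmod q\\(x(x-\rho),q)=1}}e\Big(\frac{\alpha\bar x+\beta\,\overline{x-\rho}}q\Big)\ll q^{1/2+\ve}(\rho,q)^{3/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $q=p^j$. If $p\nmid\rho$, substitute $t=1-\rho\bar x$. Up to a phase we obtain the sum of $e(\bar\rho(\beta\bar t-\alpha t)/q)$ over $t\not\equiv0,1\pmod p$. This is $O(q^{1/2})$, by Weil's bound if $j=1$ and by \cite[Lemmas 12.2, 12.3]{IK} if $j\ge2$.

If $p\mid\rho$, the same lemmas bound the sum by $p^{\lceil j/2\rceil}$ times the number of solutions of $\alpha(1-\rho\bar x)^2+\beta\equiv0$ modulo $p^{\lfloor j/2\rfloor}$. There are $O((\rho,q))$ solutions.
\end{proof}

We shall also use Bombieri's inequality
\begin{equation}\label{bom}
\sum_j|\langle b,\phi_j\rangle|^2\le\|b\|^2\max_j\sum_{j'}|\langle\phi_j,\phi_{j'}\rangle| .
\end{equation}
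Finally, we fix a Schwartz function $W\ge0$, with $W\ge1$ on $[-1,1]$, whose Fourier transform is supported in $(-1,1)$.

\section{Proof of Theorem \ref{T1}}

We must show that $\int|G|^{12}\ll N^{2+\ve}$. The set where $|G|^2\le N^{2/5}$ contributes $O(N^2)$. By \eqref{miller}, it is enough to prove the following. If $N^{2/5}\le V\le N^{1/2+\ve}$, and $\alpha_1,\dots,\alpha_R$ are $1/N$-spaced points with $|G(\alpha_j)|^2\ge V$, then
\begin{equation}\label{LV}
R\ll N^{3+\ve}V^{-6}.
\end{equation}

Fix a small $\theta>0$, take $\ve$ much smaller, and put $Q_0=VN^{-\theta}\le N^{1/2}$. Write $\alpha_j=a_j/c_j+\xi_j$ with $(a_j,c_j)=1$, $c_j\le Q_0$ and $|\xi_j|\le1/(c_jQ_0)$. Let $K_j=\max(1,N|\xi_j|)$. At the cost of logarithms we may assume that $Q\le c_j<2Q$, that $K\le K_j<2K$, and that the $\xi_j$ have one sign. Then $QK\le N/Q_0$.

Insert Lemma \ref{wkb} and a smooth dyadic partition into \eqref{G1}. Each $G(\alpha_j)$ becomes a sum of $O(N^\ve)$ expressions $\sum_nA(n,d)n^{-1/2}\phi_j(n)$, where $d\mid c_j$ and
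\[
\phi_j(n)=c_j^{-1/2}\Kl(\bar a_j,\pm n;c_j/d)\,e(\mu_j\sqrt n)\,u_j(n),\qquad\mu_j=-2d\operatorname{sgn}(\xi_j)\sqrt{\frac N{c_j^3K_j}} .
\]
The weight $u_j$ satisfies the derivative bounds of Lemma \ref{wkb}, and is supported on $n\asymp Y$ with $Y\ll N^{\ve-1}(QK)^3d^{-2}$. For each $j$, one of these expressions has square modulus $\gg VN^{-\ve}$. We fix $d$, $Y$ and the sign, and count the corresponding $j$.

Note that $\mu_j\sqrt Y\ll KN^\ve$. For given $a_j$ and $c_j$, a unit interval contains $O(N^\ve)$ of the numbers $\mu_j\sqrt Y$. This is clear if $K\le N^\ve$. Otherwise $|\mu_j|\sqrt Y\asymp K$, and it follows because the $K_j$ are $1$-spaced.

Put $B=1+|\mu_j-\mu_{j'}|\sqrt Y$. Open the Kloosterman sums in $\langle\phi_j,\phi_{j'}\rangle$ and apply Poisson summation. This produces the integrals
\[
\int u_j(t)\overline{u_{j'}(t)}\,e\big((\mu_j-\mu_{j'})\sqrt t\pm yt\big)\,dt,\qquad y\in\frac{xd}{c_j}-\frac{x'd}{c_{j'}}+\Z ,
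\]
where $x$ and $x'$ are reduced residues. They are negligible unless $|y|\le BN^\ve/Y$, and they are $O(YB^{-1/2}N^\ve)$ by the second derivative test.

Each $y$ is a multiple of $1/[c_j/d,c_{j'}/d]$ and arises from at most $(c_j/d,c_{j'}/d)$ pairs $x,x'$. Hence the terms with $y\ne0$ contribute $O(N^\ve QB^{1/2}d^{-2})$. The terms with $y=0$ have $c_j=c_{j'}$ and $x=x'$. They are negligible unless $B\le N^\ve$, and they form a Ramanujan sum, so they contribute $O(N^\ve Y(a_j-a_{j'},c_j/d)/c_j)$. Summed over $j'$, this is $O(YN^\ve)$.

Divide the points into groups on which $\mu_j\sqrt Y$ varies by at most $(Q_0/Q)^2$. The number of groups is
\[
\ll1+N^\ve KQ^2Q_0^{-2}\ll N^{1+\ve}Q_0^{-2}.
\]
For a group of $R'$ points, \eqref{RS} and \eqref{bom} give
\[
R'V\ll N^\ve\big(d^{3/4}Y+R'Q_0\big).
\]
The last term is absorbed by the left side, so $R'\ll N^{2+\ve}Q_0^{-3}V^{-1}d^{-5/4}$. Summing over the groups and over $d$, we get $R\ll N^{3+5\theta+\ve}V^{-6}$. Since $\theta$ is arbitrary, \eqref{LV} follows. \qed

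\section{Proof of Theorem \ref{T2}}

Let $V=N^{1/4+\eta}$ and $\Omega=\{|G|^2\ge V\}$. Since $\eta$ is arbitrary, it is enough to prove that
\begin{equation}\label{flat}
\int_\Omega|G|^2\ll N^{-\delta}.
\end{equation}
Choose an integer $k\ge3/\eta$ and put
\[
L=N^{1/(2k)},\qquad U=L^{9/20},\qquad Z=L^{1/50},\qquad C=3UZN^{1/2},\qquad M=C^3N^{\ve-1}.
\]
The letter $\ell$ denotes a prime with $\ell\sim L$. We first treat fractions whose denominators have a large common factor.

\begin{lemma}\label{hal}
Let $|\xi|\le1/N$ and $q\le C/L$. Let $\mathcal R$ be the set of reduced fractions $a/c$ modulo $1$ with $c=q\ell\in[N^{1/2},C]$ and $a/c+\xi\in\Omega$. Then
\[
\sum_{a/c\in\mathcal R}|G(a/c+\xi)|^2\ll MN^\ve .
\]
\end{lemma}

\begin{proof}
We use \eqref{G2}. By \eqref{one}, the $O(1)$ primes $\ell\mid q$ contribute $O(MN^\ve)$, and the divisors $d$ with $\ell\mid d$ contribute $O((M+CL^{3/4})N^\ve)=O(MN^\ve)$.

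Now let $d\mid q$ and $\ell\nmid q$. Apply \eqref{bom} to the vectors $c^{-1/2}\Kl(\bar a,n;c/d)W(nd/M)^{1/2}$, and compute their inner products by Poisson summation.

For $\ell=\ell'$ only the zero frequency occurs, since $M>c$. The inner product is $O(M(a-a',c/d)/(cd))$, and its sum over $a'$ is $O(MN^\ve/d)$.

For $\ell\ne\ell'$ the inner product is
\[
\ll\frac M{dN^{1/2}}\sum_{|r|\le2L}\Big|\sums_{x\bmod c/d}\ \sums_{x'\bmod c'/d}e\Big(\frac{\overline{ax}}{c/d}-\frac{\overline{a'x'}}{c'/d}\Big)\Big|,
\]
where the inner sums are restricted by $x\ell'-x'\ell\equiv r\pmod{q\ell\ell'/d}$. This congruence forces $r\ne0$, determines $x$ modulo $\ell$ and $x'$ modulo $\ell'$, and gives $x'\equiv\ell'\bar\ell(x-r\overline{\ell'})\pmod{q/d}$. By Lemma \ref{weil}, the inner product is $O(d^{-1}L^4N^{1/4+\ve})$.

The sum in the lemma is therefore $\ll N^\ve(M+|\mathcal R|L^4N^{1/4})$. It is also at least $|\mathcal R|V$, so the second term can be dropped.
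\end{proof}

It remains to show that such fractions cover all frequencies outside a set on which $|G|^2$ has small integral. Every $\alpha$ has an approximation $|\alpha-a_1/q_1|\le1/(q_1ZN^{1/2})$ with $(a_1,q_1)=1$ and $q_1\le ZN^{1/2}$. By Lemma \ref{mean}, applied dyadically, the $\alpha$ with $q_1\le N^{1/2}$ contribute $O(N^\ve/Z)$ to \eqref{flat}.

Let $q_1>N^{1/2}$, so that $|\alpha-a_1/q_1|\le1/(ZN)$. Define $a_2,q_2$ by $a_2q_1-a_1q_2=1$ and $1\le q_2\le q_1$. The pair $(q_1,q_2)$ determines $a_1/q_1$ modulo $1$. For coprime $u,v$ with $u\sim U$ and $1\le v\le U/2$, the fraction
\begin{equation}\label{frac}
\frac ac=\frac{ua_1+va_2}{uq_1+vq_2}
\end{equation}
is reduced, has $N^{1/2}\le c\le C$, and lies within $1/N$ of $\alpha$.

The residues $-v\bar u$ are distinct modulo $\ell$, because $U^2<L$. They form a set $\Sigma_\ell$ of size $\sigma\asymp U^2$. If $q_1\bar q_2\in\Sigma_\ell$, then $\ell$ divides the denominator of one of the fractions \eqref{frac}. Put
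\[
\lambda=\sum_\ell\frac\sigma{\ell-1}\asymp\frac{U^2}{\log L},
\]
and call $(q_1,q_2)$ \emph{bad} if $q_1\bar q_2\in\Sigma_\ell$ for fewer than $\lambda/2$ primes $\ell$.

To count the bad pairs we use Young's large sieve \cite{Yo}. In dual form it states that
\begin{equation}\label{young}
\sum_{\substack{q_1q_2\le H\\(q_1,q_2)=1}}\Big|\sum_{r\le R}\ \sums_{\chi\bmod r}\beta_\chi\chi(q_1)\bar\chi(q_2)\Big|^2\ll(R^2+H)^{1+\ve}\sum_\chi|\beta_\chi|^2,
\end{equation}
where $\chi$ runs over primitive characters.

Let $Y_\ell=\mathbf 1(q_1\bar q_2\in\Sigma_\ell)-\sigma/(\ell-1)$ if $\ell\nmid q_1q_2$, and $Y_\ell=0$ otherwise. Then $Y_\ell$ is a combination of the functions $\chi(q_1)\bar\chi(q_2)$ with $\chi$ non-principal modulo $\ell$, and the squared moduli of the coefficients have sum at most $\sigma/(\ell-1)$. Let $e_k$ be the $k$-th elementary symmetric function of the $Y_\ell$. By \eqref{young} with $R=(2L)^k$ and $H=Z^2N$,
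\[
\sum_{q_1,q_2}|e_k|^2\ll N^{1+\ve}Z^2\lambda^k .
\]
For a bad pair, $|\sum Y_\ell|\asymp\lambda$ and $\sum|Y_\ell|^j\le2\lambda$ for all $j\ge1$. Newton's identities then give $k!\,e_k=(\sum Y_\ell)^k+O(\lambda^{k-1})$, so $|e_k|\gg\lambda^k$. Hence there are $O(N^{11/20+\ve}Z^2)$ bad pairs.

The corresponding $\alpha$ form a set $\mathcal E$ of measure $O(N^{-9/20+\ve}Z)$. By H\"older's inequality and Theorem \ref{T1},
\[
\int_{\mathcal E}|G|^2\le|\mathcal E|^{5/6}\Big(\int_0^1|G|^{12}\Big)^{1/6}\ll N^{-1/24+\ve}Z\ll N^{-1/40}.
\]
Each remaining $\alpha$ has at least $\lambda/2$ representations $a/(q\ell)+\xi$ of the kind in Lemma \ref{hal}. The contribution of these $\alpha$ to \eqref{flat} is thus
\[
\ll\frac1\lambda\cdot\frac1N\cdot\frac CL\cdot MN^\ve\ll N^\ve\,\frac{U^2Z^4}L=N^\ve L^{-1/50}.
\]
This proves \eqref{flat}. \qed

\section{Differencing in a tensor product}

Fix $s\ge1$, and let $p,p_1,\dots,p_s\sim P$ be distinct primes, with $P$ large. Put $q=p^2p_1\cdots p_s$. By the Chinese remainder theorem,
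\[
\ell^2(\Z/q)=\ell^2(\Z/p^2)\otimes\ell^2(\Z/p_1)\otimes\cdots\otimes\ell^2(\Z/p_s).
\]
Call a tensor product $T=T_0\otimes\cdots\otimes T_s$ of unitary operators \emph{admissible} if
\begin{itemize}
\item $T_0$ is multiplication by $e(\beta a/p^2)$ for some $\beta$ with $p\nmid\beta$, and
\item $T_i^{p_i}$ is a scalar for $1\le i\le s$.
\end{itemize}
For $(\kappa,q)=1$, let $\mathcal V_\kappa$ be the matrix with entry $q^{-1/2}e(\kappa\,\overline{ax}/q)$ when $(ax,q)=1$, and entry $0$ otherwise. Its non-zero block is a submatrix of a unitary Fourier matrix, with rows and columns permuted, so $\|\mathcal V_\kappa\|\le1$. Let $\mathcal U_\tau\phi(x)=\phi(x-\tau)$.

\begin{lemma}\label{key}
Let $T,T'$ be admissible, let $(\kappa\kappa',q)=1$, and let $p\nmid\tau$. Suppose that the unit vectors $\psi,\psi'$ satisfy $\|T\psi-\psi\|\le P^{-4}$ and $\|T'\psi'-\psi'\|\le P^{-4}$. Then
\[
\langle\mathcal V_\kappa\,\mathcal U_\tau\mathcal V_{\kappa'}^*\psi',\psi\rangle\ll_sP^{-1/2^s}.
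\]
\end{lemma}

\begin{proof}
The operator in question is a tensor product $\mathcal X=\mathcal X_0\otimes\cdots\otimes\mathcal X_s$ of contractions. The factor $\mathcal X_0$ has the same form modulo $p^2$, with units that we again call $\kappa,\kappa'$. By the singular value decomposition, every contraction is the mean of two unitary operators. We may therefore assume that $\mathcal X_1,\dots,\mathcal X_s$ are unitary.

\emph{Removing the primes $p_i$.} Let $k_i=p_i(j_i-j_i')$, where all the $j_i,j_i'$ are independent and uniform in $\{0,\dots,p-1\}$. Then $k_i\ll P^2$, and the $k_i$ are independent and uniform modulo $p$. Define
\[
\mathcal Y_1=\mathcal X^*T^{k_1}\mathcal X,\qquad\mathcal Y_{i+1}=\mathcal Y_i^*\,T'^{\,k_{i+1}}\,\mathcal Y_i\,T'^{\,-k_{i+1}} .
\]
We have $\psi=\E\,T^{-p_1j_1}\psi+O(P^{-2})$. Cauchy's inequality gives
\[
|\langle\mathcal X\psi',\psi\rangle|^2\le\|\E\,T^{p_1j_1}\mathcal X\psi'\|^2+O(P^{-2})\le\E\,|\langle\mathcal Y_1\psi',\psi'\rangle|+O(P^{-2}).
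\]
The same argument, followed by the replacement of one $\psi'$ by $T'^{\,-k_{i+1}}\psi'$, gives
\[
|\langle\mathcal Y_i\psi',\psi'\rangle|^2\le\E_{k_{i+1}}|\langle\mathcal Y_{i+1}\psi',\psi'\rangle|+O(P^{-2}).
\]
By induction, $\mathcal Y_i$ is a scalar on the factors belonging to $p_1,\dots,p_i$. Hence $\mathcal Y_s$ is a unimodular multiple of $\mathcal W\otimes1$, where $\mathcal W$ is the same word in $\mathcal X_0$, $T_0$ and $T_0'$.

Averaging the conjugates of $\mathcal Y_s$ by $T'^{\,j}$ over $0\le j<p^2$ changes $\langle\mathcal Y_s\psi',\psi'\rangle$ by $O(P^{-2})$, and it replaces $\mathcal W$ by its diagonal. Since $\psi'$ does not depend on the $k_i$, we obtain
\begin{equation}\label{diag}
|\langle\mathcal X\psi',\psi\rangle|^{2^s}\ll\max_{a\bmod p^2}\E\,|\mathcal W(a,a)|+P^{-2}.
\end{equation}

\emph{The factor $p^2$.} For $u,z\in\mathbb F_p$, let $\mathbf e_{u,z}$ be a unit vector supported on $a\equiv u\pmod p$ with $\mathbf e_{u,z}(a+p)=e(z/p)\mathbf e_{u,z}(a)$. These vectors form an orthonormal basis. Using $\overline{a+pm}\equiv\bar a-pm\bar a^2\pmod{p^2}$, one finds that our operators act on this basis, up to phases, by the maps
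\begin{gather*}
T_0:(u,z)\mapsto(u,z+\beta),\qquad\mathcal U_\tau:(u,z)\mapsto(u+\tau,z),\\
\mathcal V_\kappa:(u,z)\mapsto\Big(\frac\kappa{u^2z},-\frac{u^3z^2}\kappa\Big).
\end{gather*}
The only exception is that $\mathcal V_\kappa\mathbf e_{u,z}=0$ when $uz=0$. Adjoints act by the inverse maps, and $\mathcal V_\kappa^*=\mathcal V_{-\kappa}$. All these maps have Jacobian $1$. The first coordinate of the image of $(u,z)$ under $\mathcal X_0$ is
\[
H(u,z)=\frac\kappa{\kappa'}\,u\,\Big(1-\frac{\tau u^2z}{\kappa'}\Big)^{-2}.
\]

Regard $k_1,\dots,k_s$ as indeterminates and work modulo $k_1^2,\dots,k_s^2$. The map belonging to $\mathcal Y_1$ is then $\mathrm{id}+k_1Z_1$. Because the Jacobian is $1$, the first component of $Z_1$ is $-\beta\,\partial_zH$.

Let $\beta'$ be the parameter of $T'$. If the map belonging to $\mathcal Y_i$ is $\mathrm{id}+k_1\cdots k_iZ_i$, then conjugation by $T_0'^{\,k_{i+1}}$ replaces $Z_i(u,z)$ by $Z_i(u,z-\beta'k_{i+1})$. The map belonging to $\mathcal Y_{i+1}$ is therefore $\mathrm{id}-k_1\cdots k_{i+1}\beta'\partial_zZ_i$. Thus $\mathcal W$ changes the first coordinate by
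\[
\pm k_1\cdots k_s\,\beta\beta'^{\,s-1}\partial_z^sH(u,z)\pmod{k_1^2,\dots,k_s^2}.
\]
For every $u\ne0$ this is a non-zero function of $z$, since $p\nmid\tau$ and $p>s+1$.

Fix $u\ne0$. All denominators met in the composition are non-zero functions of $z$ when the $k_i$ vanish. So the change in the first coordinate is a well-defined, non-zero rational function of $(z,k_1,\dots,k_s)$, of degree $O_s(1)$. It has $O_s(p^s)$ zeros in $\mathbb F_p^{s+1}$.

The delta function at $a\equiv u\pmod p$ is a combination of the $p$ vectors $\mathbf e_{u,z}$, with coefficients of modulus $p^{-1/2}$. Hence $p\,|\mathcal W(a,a)|$ is at most the number of $z$ for which $\mathcal W\mathbf e_{u,z}$ is non-zero and has first coordinate $u$. It follows that $\E\,|\mathcal W(a,a)|\ll_s1/p$. If $p\mid a$, then $\mathcal W(a,a)=0$. The lemma now follows from \eqref{diag}.
\end{proof}

\section{Proof of Theorem \ref{T3}}

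\subsection*{Reduction to smooth functions}
Let $\mathcal N'=[\mathcal N,\mathcal N]$ and $\nu=\dim\mathcal N+3$. Suppose that $\Phi(zx)=\chi(z)\Phi(x)$ for a character $\chi$ of $\mathcal N'/(\mathcal N'\cap\Lambda)$. Let $w_0$ be supported in $[1,2]$, and suppose that $\Phi$ and $w_0$ have $C^\nu$ norms at most $1$. Put
\[
\phi(n)=\Phi(g^nx)w_0(n/N),\qquad F=N^{-1/2}\hat\phi .
\]
We shall prove that
\begin{equation}\label{goal}
\frac1N\sum_nA(1,n)\overline{\phi(n)}=\int_0^1G\overline F\ll N^{-\delta_0},
\end{equation}
with $\delta_0>0$ depending only on $\dim\mathcal N$.

This suffices. Indeed, discard the terms $n\le X^{1/2}$, and smooth both the Lipschitz function and the cutoffs of the dyadic intervals at the relative scale $X^{-\delta'}$. By \eqref{RS} and Cauchy's inequality, this costs $O(X^{1-\delta'/2})$. Then expand the smoothed function in characters of the torus $\mathcal N'/(\mathcal N'\cap\Lambda)$. The $C^\nu$ norms of the terms have sum $X^{O(\delta')}$. So \eqref{goal} gives the theorem when $\delta'$ is small.

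Let $s$ be large in terms of $\dim\mathcal N$, and put
\[
Q=N^{0.36},\quad P=Q^{1/(s+2)},\quad L=N^{0.28}P^{-1/2},\quad V=N^{0.26},\quad\varrho=P^{-6}.
\]
Below, $\ell\sim L$ is a prime, and $q'$ is a product of $s$ distinct primes $p_i\sim P$.

\subsection*{Symmetries of the nilsequence}
For $y=(\lambda,u,\vartheta)\in\operatorname{Lie}(\mathcal N)\times\R^2$, let
\[
\phi_y(n)=\Phi(\exp(\lambda)g^nx)\,w_0(n/N+u)\,e(\vartheta n/N),\qquad F_y=N^{-1/2}\hat\phi_y .
\]
By Sobolev's inequality in $y$ and Parseval's identity, the function $J(\alpha)=\sup_{|y|\le1}|\nabla_yF_y(\alpha)|$ satisfies $\|J\|_2\ll1$.

\begin{lemma}\label{sym}
For each pair $(\ell,q')$ there are integers $h,k$ with $\ell\mid h$ and $0<h\le N$, a vector $y\ll\varrho$, and a number $\zeta$ of modulus $1$, such that
\[
F_y(\alpha)=\zeta\,e(-h\alpha)F(\alpha-k/q')\qquad\text{for all }\alpha .
\]
\end{lemma}

\begin{proof}
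Identify $\mathcal N/\mathcal N'$ with $\R^D$ so that $\Lambda$ maps onto $\Z^D$. The formula $e(\theta(\gamma))=\chi([\gamma,g])$ defines a homomorphism $\theta:\Lambda\to\R/\Z$. For $j\ge0$, choose $\gamma_j\in\Lambda$ so that the image of $g^{\ell j}\gamma_j^{-1}$ lies in the unit cube.

By the box principle there are $j'<j\ll\varrho^{-D-1}N/q'$ for which these images differ by $O(\varrho)$, and for which $q'\theta(\gamma_j)$ and $q'\theta(\gamma_{j'})$ differ by at most $\varrho q'/N$ modulo $1$. Put $h=\ell(j-j')$ and $\gamma=\gamma_j\gamma_{j'}^{-1}$. Then
\[
h\ll N^{0.92}P^{6D+8},
\]
so $h\le\varrho N$ for large $s$. Moreover $g^h=\exp(\lambda)z\gamma$ with $\lambda\ll\varrho$ and $z\in\mathcal N'$, and $\theta(\gamma)=k/q'+\vartheta/N$ with $|\vartheta|\le\varrho$.

Write $x=x_0\Lambda$. Since commutators are central,
\[
g^{n+h}x=\exp(\lambda)\,z\,[\gamma,g]^n[\gamma,x_0]\,g^nx .
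\]
Hence $\phi(n+h)$ is a unimodular constant times $e(kn/q')\phi_y(n)$, where $y=(\lambda,h/N,\vartheta)$. Taking Fourier transforms proves the lemma.
\end{proof}

\subsection*{The circle method}
Let $\mathcal C$ be the set of moduli $c=q\ell$, where $q=p^2q'$ and $p\sim P$ is a prime not dividing $q'h$. Here $h=h(\ell,q')$ is given by Lemma \ref{sym}. Only $O_s(1)$ primes $p$ are excluded for each pair $(\ell,q')$. Thus every $c$ satisfies $c\le C$ for some $C\asymp QL$, and
\begin{equation}\label{size}
\mathcal L:=\sum_{c\in\mathcal C}\varphi(c)\gg N^{-\ve}P^{s+1}QL^2\gg N^{-\ve}C^2/P .
\end{equation}
Define
\[
I^*(\alpha)=\frac N{2\mathcal L}\sum_{c\in\mathcal C}\ \sums_{a\bmod c}\mathbf 1\Big(\Big\|\alpha-\frac ac\Big\|\le\frac1N\Big),
\]
and define $I$ in the same way, with all residues $a$. The mean of $I^*$ is $1$, and the mean $I_0$ of $I$ is at most $2$. For $r\ne0$, the $r$-th Fourier coefficient of either function is $\ll C|r|^\ve\mathcal L^{-1}\min(1,N/|r|)$. Therefore
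\begin{equation}\label{jut}
V^{1/2}\big(\|I^*-1\|_2+\|I-I_0\|_2\big)\ll P^{3/2}N^{-0.01+\ve}\ll\varrho .
\end{equation}

Put $F_y^\flat=F_y\min(1,V^{1/2}/|F_y|)$ and $F^\flat=F_0^\flat$. The set where $F\ne F^\flat$ has measure $O(N^{-0.26})$. By Theorem \ref{T2}, in the form proved for $G$, and by \eqref{jut},
\begin{equation}\label{red}
\int_0^1G\overline F=\int_0^1G\overline{F^\flat}\,I^*+O(N^{-\delta}+\varrho),
\end{equation}
with an absolute $\delta>0$.

For $c\in\mathcal C$ and $|\xi|\le1/N$, define vectors in $\ell^2(\Z/c)$ by
\[
G_c(a)=G(a/c+\xi)\,\mathbf 1((a,c)=1),\qquad F_c(a)=F^\flat(a/c+\xi).
\]
Write $\mathcal A$ for the operation $\frac N{2\mathcal L}\int_{-1/N}^{1/N}\sum_{c\in\mathcal C}(\cdots)\,d\xi$. The integral on the right of \eqref{red} is $\mathcal A\langle G_c,F_c\rangle$.

With the data of Lemma \ref{sym}, put
\[
(T_c\psi)(a)=\zeta\,e(-h\xi-ha/c)\,\psi(a-k\ell p^2).
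\]
This operator acts trivially on the factor $\ell^2(\Z/\ell)$, because $\ell\mid h$. On $\ell^2(\Z/q)$ it is admissible, because $p\nmid h$. Let $\Pi_c$ be the orthogonal projection onto its eigenspaces with eigenvalue within $P^{-4}$ of $1$.

The truncation commutes with translations and with multiplication by numbers of modulus $1$. Hence $T_cF_c(a)=F_y^\flat(a/c+\xi)$. The truncation is also $1$-Lipschitz, so $|F_y^\flat-F^\flat|\ll H:=\min(\varrho J,V^{1/2})$, a function independent of $c$. By \eqref{jut},
\[
\mathcal A\|F_c\|^2=\int|F^\flat|^2I\ll1,\qquad\mathcal A\|T_cF_c-F_c\|^2\ll\int H^2I\ll\varrho^2 .
\]
Since $\|F_c-\Pi_cF_c\|\le P^4\|T_cF_c-F_c\|$, we conclude that
\begin{equation}\label{cs}
\mathcal A\langle G_c,F_c\rangle\ll\big(\mathcal A\|\Pi_cG_c\|^2\big)^{1/2}+P^{-2}\big(\mathcal A\|G_c\|^2\big)^{1/2}.
\end{equation}

\subsection*{The dual sums}
There are $O(P^{s+1})$ values of $q$. In view of \eqref{size}, \eqref{red} and \eqref{cs}, the estimate \eqref{goal} will follow if we show that, for fixed $q$ and $\xi$,
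\begin{equation}\label{last}
\sum_\ell\|G_{q\ell}\|^2\ll N^\ve QL^2,\qquad\sum_\ell\|\Pi_{q\ell}G_{q\ell}\|^2\ll N^\ve QL^2P^{-1/2^s}.
\end{equation}
The sums are over the $\ell$ with $q\ell\in\mathcal C$.

Apply \eqref{G2} with $K=1$, so that $M\asymp N^\ve QL^2P^{-1/2}$. By \eqref{one}, the divisors $d$ with $\ell\mid d$ contribute $O(N^\ve QL^{7/4})$ to either sum. For $d\mid q$, the reduced fractions with denominators $q\ell/d$ are $\gg d/(QL^2)$ apart. By \eqref{one} and the large sieve, this $d$ contributes $O(N^\ve QL^2d^{-1/4})$. This proves the first bound in \eqref{last}. Since $d>1$ implies $d>P$, it also reduces the second bound to $d=1$.

Write $b=b_{1,t}$. Opening the Kloosterman sum, we have for $(a,c)=1$
\[
B_{1,t}(a,c)=\frac1{\sqrt{q\ell}}\sums_{x\bmod q}\ \sums_{m\bmod\ell}e\Big(\frac{\overline{ax\ell^2}}q\Big)e\Big(\frac{\overline{amq^2}}\ell\Big)\hat b\Big(\frac xq+\frac m\ell\Big).
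\]
The matrix modulo $\ell$ is a contraction, and $\Pi_{q\ell}$ acts only on the factor $\ell^2(\Z/q)$. It therefore suffices to bound
\begin{equation}\label{form}
\sum_\ell\ \sums_{m\bmod\ell}\big\|\Pi_{q\ell}\,\mathcal V_{\bar\ell^2}\,R_{\ell,m}b\big\|^2,\qquad(R_{\ell,m}b)(x)=\hat b\Big(\frac xq+\frac m\ell\Big).
\end{equation}
By duality and Schur's test, \eqref{form} is at most
\[
\|b\|^2\max_{\ell,m}\sum_{\ell',m'}\big\|\Pi_{q\ell}\,\mathcal V_{\bar\ell^2}\,\mathcal K\,\mathcal V_{\overline{\ell'}^2}^*\,\Pi_{q\ell'}\big\|,
\]
where $\mathcal K$ is the matrix
\[
\mathcal K(x,x')=\sum_nW\Big(\frac nM\Big)e\Big(n\Big(\frac{x-x'}q+\frac m\ell-\frac{m'}{\ell'}\Big)\Big).
\]
By Poisson summation, $\mathcal K$ vanishes unless there are integers $\tau$ and $r$ with
\[
\frac\tau q+\frac m\ell-\frac{m'}{\ell'}\equiv\frac r{q\ell\ell'}\pmod1,\qquad|r|<\frac{q\ell\ell'}M\ll P^{1/2}.
\]
Since $M>2q$, the class of $\tau$ modulo $q$ is unique, and $\mathcal K$ is $O(M)$ times the translation $\mathcal U_\tau$.

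The condition implies $\|qm/\ell-qm'/\ell'\|<q/M$. The fractions $qm'/\ell'$ are distinct modulo $1$ and are $\gg L^{-2}$ apart. So for given $(\ell,m)$ there are $O(QL^2/M)$ possible pairs $(\ell',m')$.

The pair $(\ell',m')=(\ell,m)$ contributes $O(M)$. For any other pair we have $0<|r|<p$ and $r\equiv\tau\ell\ell'\pmod q$, so $p\nmid\tau$. Lemma \ref{key} bounds the contribution of such a pair by $O(MP^{-1/2^s})$. Hence \eqref{form} is
\[
\ll N^\ve\big(M+QL^2P^{-1/2^s}\big)\ll N^\ve QL^2P^{-1/2^s}.
\]
This proves \eqref{last}, and with it Theorem \ref{T3}. \qed

\section{Conclusion and discussion}

The coefficients of a Maass form for $SL_3(\Z)$ resonate with $e(\alpha n^{1/3})$ at special values of $\alpha$. Theorem \ref{T3} shows that their correlation with any two-step nilsequence is smaller than the trivial bound by a power of $X$. The saving is small: our $\delta$ decreases exponentially with $\dim\mathcal N$. For this reason the theorem does not give a power saving for the $U^3$ norm itself.

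Two restrictions are built into the method. First, for moduli near $N^{1/2}$ the dual sum in \eqref{vor} has about the length of the modulus. For $m\ge4$ it has length at least $N$, and the common factor $q$ gives no gain. Second, Lemma \ref{sym} requires a shift of the test sequence to differ from it essentially by a linear phase. This fails for $e(\alpha n^\beta)$ with non-integral $\beta>1$, and for phases of degree three or more. We obtain nothing in these cases.

\end{document}
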